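\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{exa}{Example}[section]
\numberwithin{equation}{section}

\newcommand{\md}{\mathrm{d}}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\ub}{\underline{u}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ve}{\varepsilon}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle_F}

\begin{document}

\title[Degenerate equations on almost Hermitian manifolds]{The Dirichlet Problem for Degenerate Fully Nonlinear Equations on Almost Hermitian Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

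\begin{abstract}
We consider concave elliptic equations with an arbitrary linear gradient term on compact almost Hermitian manifolds with boundary. Assuming only that an admissible subsolution exists, we prove an a priori $C^2$ estimate up to the boundary which depends neither on a gradient bound nor on the non-degeneracy of the equation. Hence the non-degenerate Dirichlet problem has a smooth solution exactly when it has a subsolution, and the degenerate problem with a subsolution has a unique $C^{1,1}$ solution. No condition on the Levi form is needed. The regularity of the solution and of the boundary data is optimal in the degenerate case.
\end{abstract}
\maketitle

\section{Introduction}\label{secintro}
Throughout, $(M,J,g)$ is a compact connected almost Hermitian manifold of real dimension $n=2m$ whose boundary is smooth and nonempty, and $\omega:=g(J\cdot,\cdot)$. We regard $\partial M$ as part of $M$, so $C^k(M)$ refers to regularity up to the boundary. We write $\ddb u:=\frac12(\md J\md u)^{(1,1)}$, which has its usual meaning when $J$ is integrable.

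Take a smooth real $(1,1)$ form $\chi$ and \emph{any} smooth real-linear bundle map $W$ from $T^*M$ to the real $(1,1)$ forms. Set
\[
\vartheta_u:=\chi+\ddb u+W(\md u),
\]
and let $\lambda(\vartheta_u)\in\R^m$ be the eigenvalues of $\vartheta_u$ with respect to $\omega$. Our subject is the Dirichlet problem
\begin{equation}\label{eq}
f(\lambda(\vartheta_u))=h\quad\text{on }M,\qquad u=\varphi\quad\text{on }\partial M.
\end{equation}
Here $f$ is a smooth symmetric function on an open symmetric convex cone $\Gamma\subsetneq\R^m$ with vertex at the origin which contains the positive orthant $\Gamma_m$. Then $\Gamma+\overline{\Gamma_m}\subset\Gamma\subset\Gamma_1:=\{\sum_j\lambda_j>0\}$; see \cite{CNS}. Our only standing assumption on $f$ is that
\begin{equation}\label{A1}
f\text{ is concave and }f_j:=\partial f/\partial\lambda_j>0\text{ on }\Gamma,\qquad 1\le j\le m.
\end{equation}
Two further conditions are common in the literature:
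\begin{gather}
\inf_Mh>\sup_{\partial\Gamma}f:=\sup_{\lambda'\in\partial\Gamma}\limsup_{\lambda\to\lambda'}f(\lambda),\label{A2}\\
\lim_{t\to+\infty}f(t\lambda)=\sup_\Gamma f\quad\text{for all }\lambda\in\Gamma.\label{A3}
\end{gather}
The problem is called non-degenerate when \eqref{A2} holds.

\begin{defn}
A function $v\in C^2(M)$ is \emph{admissible} if $\lambda(\vartheta_v)\in\Gamma$ on $M$. An \emph{admissible subsolution} of \eqref{eq} is an admissible $\ub$ with $f(\lambda(\vartheta_{\ub}))\ge h$ on $M$ and $\ub=\varphi$ on $\partial M$. It is \emph{$\delta$-strict}, where $\delta>0$, if
\begin{equation}\label{strict}
\lambda(\vartheta_{\ub}-\delta\omega)\in\Gamma\quad\text{and}\quad f(\lambda(\vartheta_{\ub}-\delta\omega))\ge h+\delta\quad\text{on }M.
\end{equation}
\end{defn}

Feng, Ge \& Zheng \cite[Theorem 1.1]{FGZ} bound $\|u\|_{C^2(M)}$ in terms of the data, an admissible subsolution and $\sup_M|\partial u|$. They assume that $J$ is integrable, that $W$ has one of two special forms, and that \eqref{A2} and \eqref{A3} hold. We remove these four hypotheses and the dependence on the gradient.

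\begin{thm}\label{main}
Let $f$ satisfy \eqref{A1}, let $h\in C^2(M)$ and $\varphi\in C^4(\partial M)$, and let $\ub$ be an admissible subsolution of \eqref{eq}. Then every admissible solution $u\in C^4(M)$ satisfies
\[
\|u\|_{C^2(M)}\le C,
\]
where $C$ depends only on $(M,J,g)$, $\chi$, $W$, $f$, $\ub$ and an upper bound for $\|h\|_{C^2(M)}$. If $\ub\in C^4(M)$ is $\delta$-strict, then $C$ depends on $\ub$ only through $\delta$ and an upper bound for $\|\ub\|_{C^4(M)}$.
\end{thm}

The norm includes the full real Hessian. We list some equations to which the theorem applies.

\begin{exa}[Hessian equations]
Let $\sigma_k$ be the $k$-th elementary symmetric polynomial, $f=\sigma_k^{1/k}$ and $\Gamma=\Gamma_k:=\{\sigma_1>0,\dots,\sigma_k>0\}$. The equation takes the form
\begin{equation}\label{hess}
\vartheta_u^k\wedge\omega^{m-k}=\psi\,\omega^m.
\end{equation}
\end{exa}
For $\psi>0$ and $W=0$, the Monge--Amp\`ere case $k=m$ goes back to Caffarelli, Kohn, Nirenberg \& Spruck \cite{CKNS} and Guan \cite{Guan98}; see J.~Zhang \cite{Zhang} for almost Hermitian manifolds. Collins \& Picard \cite{CP} solved the case of general $k$ on Hermitian manifolds.

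When $\psi$ may vanish, Krylov \cite{Kr1} proved global $C^{1,1}$ regularity on strictly pseudoconvex domains in $\C^m$. For the homogeneous Monge--Amp\`ere equation on K\"ahler manifolds with weakly pseudoconcave boundary, it was proved by Chu, Tosatti \& Weinkove \cite{CTW}, building on Chen \cite{Chen}; see also \cite{Bou,Chu}.

\begin{exa}[Hessian quotient equations]
Let $f=(\sigma_k/\sigma_\ell)^{1/(k-\ell)}$ on $\Gamma_k$, with $0\le\ell<k\le m$. For $m\ge2$ one may also compose $f$ with the map $\lambda\mapsto\big(\frac1{m-1}\sum_{j\ne i}\lambda_j\big)_{1\le i\le m}$.
\end{exa}
The non-degenerate quotient equations with $k=m$ were solved by Guan \& Sun \cite{GS} for $W=0$, and in \cite{FGZ} for special $W$. The composed operator with $(k,\ell)=(m,0)$ is that of the Gauduchon conjecture \cite{STW}, and Yuan \cite{Y2} solved its Dirichlet problem.

\begin{exa}
For $m\ge2$, the function $f=-\sum_je^{-\lambda_j}$ on $\Gamma_1$ satisfies \eqref{A1} but not \eqref{A3}.
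\end{exa}

For general $f$, the closest results we know are those of Yuan. In \cite{Y2,Y3} he solves the non-degenerate problem on Hermitian manifolds for $W=0$ under \eqref{A3} and one of two further conditions. Either $f(\lambda_1,\dots,\lambda_m+t)\to\sup_\Gamma f$ as $t\to\infty$, which excludes the quotients $\sigma_k/\sigma_\ell$ with $\ell\ge1$, or the Levi form satisfies a sign condition, which for $\Gamma=\Gamma_m$ is weak pseudoconcavity. Under the condition on the Levi form he also finds solutions of the degenerate problem with bounded Laplacian. Special gradient terms are allowed in \cite{Y1}, and the structural conditions are relaxed in \cite{Y4}; in both papers the degenerate problem is again treated under a condition on the boundary.

On closed almost Hermitian manifolds, second order estimates are due to Chu, Huang \& Zhang \cite{CHZ}, and to Huang \& Zhang \cite{HZ} for arbitrary $W$. For $W=0$, gradient estimates which avoid Liouville theorems were recently given by Chu \& Liu \cite{CL} for Hessian equations on K\"ahler manifolds, and by Guo \& Song \cite{GuoSong} on closed Hermitian manifolds.

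Theorem \ref{main} gives a complete criterion in the non-degenerate case.

\begin{thm}\label{smooth}
Let $h$ and $\varphi$ be smooth, and assume \eqref{A1} and \eqref{A2}. Then \eqref{eq} has an admissible solution $u\in C^\infty(M)$ if and only if it has an admissible subsolution. The solution is unique.
\end{thm}

Since the estimate does not involve \eqref{A2}, it also solves the degenerate problem.

\begin{thm}\label{degen}
Let $f$ satisfy \eqref{A1} and extend continuously to $\overline\Gamma$. Let $\varphi\in C^{3,1}(\partial M)$ and $h\in C^{1,1}(M)$, with $h\ge\sup_{\partial\Gamma}f$. If \eqref{eq} has an admissible subsolution, then there is a unique $u\in C^{1,1}(M)$ with $u=\varphi$ on $\partial M$ such that $\lambda(\vartheta_u)\in\overline\Gamma$ and $f(\lambda(\vartheta_u))=h$ almost everywhere.
\end{thm}

This applies to \eqref{hess} whenever $\psi\ge0$ and $\psi^{1/k}\in C^{1,1}(M)$. To our knowledge, even the following special case is new for K\"ahler manifolds with general boundary.

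\begin{cor}
Suppose that $\varphi\in C^{3,1}(\partial M)$ extends to $\ub\in C^2(M)$ with $\omega+\ddb\ub>0$. Then the problem
\[
\omega+\ddb u\ge0,\qquad(\omega+\ddb u)^m=0,\qquad u|_{\partial M}=\varphi
\]
has a unique solution $u\in C^{1,1}(M)$.
\end{cor}

Classical examples, recalled in Section \ref{secexist}, show that in Theorem \ref{degen} the solution need not be $C^2$, and that $C^{3,1}$ cannot be weakened to $C^{3,\alpha}$ with $\alpha<1$.

The main difficulty is the double normal derivative on $\partial M$. We follow the scheme of Krylov \cite{Kr1,Kr2}, as simplified by Ivochkina, Trudinger \& Wang \cite{ITW}: the normal derivative is shown to be semiconcave along $\partial M$, with a constant in which the quantity to be estimated has a small coefficient. The operator on $TM$ used below comes from Krylov's method of quasiderivatives, and barriers with a small exponent occur in Zhou \cite{Zhou}. These works use a fixed smooth defining function which is a barrier for every linearization of the equation. Such a function need not exist here. We use $u-\ub$ instead, as Guan \cite{Guan98} did for the mixed derivatives.

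The new ingredient is the auxiliary function \eqref{Phi}. It tolerates the uncontrolled derivatives of $u-\ub$, and it leads to a Hessian bound which is quadratic in the gradient, as in Hou, Ma \& Wu \cite{HMW}. The blow-up argument of Dinew \& Ko{\l}odziej \cite{DK} and Sz\'ekelyhidi \cite{Sz} then bounds the gradient. Because of this last step, the constant in Theorem \ref{main} is not explicit.

Section \ref{secpre} sets up the notation and differentiates the equation, and Section \ref{seczero} gives the zero order estimate. The second order estimates near the boundary and in the interior occupy Sections \ref{secbd} and \ref{secint}. Section \ref{secgrad} completes the proof of Theorem \ref{main}, and Section \ref{secexist} contains the proofs of Theorems \ref{smooth} and \ref{degen}.

\section{Preliminaries}\label{secpre}
From now on we work in real coordinates. Indices run from $1$ to $n$, repeated indices are summed, and subscripts on functions denote partial derivatives. We write $\nabla$ for the Levi-Civita connection of $g$, and $d$ for the distance to $\partial M$.

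\subsection{Frames and Charts}
Identify $\C^m$ with $(\R^n,J_0)$, so that $\mathfrak u(m)$ consists of the skew matrices commuting with $J_0$. For a real symmetric matrix $A$, the matrix $\frac12(A+J_0^TAJ_0)$ is a Hermitian endomorphism of $\C^m$. Let $\lambda(A)\in\R^m$ be its eigenvalues, in decreasing order, and put $F(A):=f(\lambda(A))$. On the convex set $\{\lambda(A)\in\Gamma\}$ the function $F$ is smooth, concave and invariant under conjugation by $U(m)$. Its gradient $(F^{ij})$ is positive definite and commutes with $J_0$.

Let $X_1,\dots,X_n$ be a local orthonormal frame with $JX_{2j-1}=X_{2j}$. In local coordinates $x$, let $X$ be the matrix with columns $X_i$. There are smooth symmetric matrices $B^0,\dots,B^n$, determined by $J,g,\chi,W$, the chart and the frame, such that
\[
\lambda(\vartheta_v)=\lambda\big(X^TD^2v\,X+B^kv_k+B^0\big)\quad\text{for every }v.
\]
This is all we shall use about $W$ and the torsion.

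Fix $d_0>0$ such that the normal exponential map identifies the collar $\{d\le d_0\}$ with $\partial M\times[0,d_0]$. A chart and frame in the collar are \emph{adapted} if $x'=(x_1,\dots,x_{n-1})$ are coordinates on $\partial M$, $x_n=d$ and $X_n=\partial_n$. The last row of $X$ is then $(0,\dots,0,1)$, and so
\begin{equation}\label{row}
\text{in an adapted chart, every derivative of $X$ has vanishing last row.}
\end{equation}
We fix finitely many charts and frames covering $M$, including adapted ones covering the collar. When computing at a point $x_0$, we make a linear change of coordinates so that $X(x_0)=I$. In an adapted chart this changes only $x'$.

\subsection{Subsolutions}
The next lemma reduces everything to strict subsolutions.

\begin{lem}\label{lemstrict}
Let $u_0\in C^2(M)$ be admissible, with $\varphi=u_0|_{\partial M}$ of class $C^{3,1}$, $C^4$ or $C^\infty$. Then there are $\delta>0$ and a function $\ub$ on $M$ of the same class, equal to $\varphi$ on $\partial M$, which satisfies \eqref{strict} with $h=f(\lambda(\vartheta_{u_0}))$.
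\end{lem}
\begin{proof}
Let $L_0$ be the linearized operator at $u_0$. It is elliptic, has continuous coefficients and has no zero order term. As $M$ is connected and $\partial M\ne\emptyset$, there is a smooth function $\eta$ on $M$ without critical points. For large $a$, we have $L_0e^{a\eta}>0$ on $M$ and $L_0e^{-ad}>0$ on the collar. Put
\[
\psi_1=\epsilon\big(e^{a\eta}-1-\max_Me^{a\eta}\big),\qquad\psi_2=e^{-ad}-1.
\]
For small $\epsilon>0$, we have $\psi_1>\psi_2$ on $\{d=d_0\}$ and $\psi_1<\psi_2$ on $\partial M$. A regularized maximum of $\psi_1$ and $\psi_2$ on the collar, extended by $\psi_1$, is a smooth function $\psi_0$ with $L_0\psi_0>0$ and $\psi_0|_{\partial M}=0$. Thus for small $t>0$, the function $u_1=u_0+t\psi_0$ is admissible and $f(\lambda(\vartheta_{u_1}))>f(\lambda(\vartheta_{u_0}))$ on $M$.

Extend $\varphi$ to a function $\tilde\varphi$ on $M$ of the same class. Approximate $u_1-\tilde\varphi$ in $C^2(M)$ by a smooth function $v$ vanishing on $\partial M$. Then $\ub=\tilde\varphi+v$ is admissible and satisfies the same strict inequality, and compactness provides $\delta$.
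\end{proof}

\subsection{The Linearized Operator}
Until the end of Section \ref{secgrad}, $\ub\in C^4(M)$ is a $\delta$-strict subsolution, $u\in C^4(M)$ is an admissible solution, and
\[
w:=u-\ub,\qquad K:=1+\sup_M|\nabla w|^2.
\]
A constant is \emph{uniform} if it depends only on $(M,J,g)$, $\chi$, $W$, $\delta$ and upper bounds for $\|\ub\|_{C^4}$ and $\|h\|_{C^2}$. The letters $C,c$ denote positive uniform constants, and further dependence is shown by a subscript.

With $H:=D^2w$, the equation reads
\begin{equation}\label{eqA}
F(A)=h,\qquad A=X^THX+R,\qquad R:=\underline A+B^kw_k,
\end{equation}
where the matrix $\underline A$ represents $\vartheta_{\ub}$ and is uniformly bounded in $C^2$. With $F^{ij}$ evaluated at $A$, the linearized operator is
\[
Lv:=F^{ij}(X^TD^2v\,X)_{ij}+b^kv_k,\qquad b^k:=F^{ij}B^k_{ij}.
\]
Concavity and \eqref{strict} give $h+\delta\le F(\underline A-\delta I)\le h-Lw-\delta\sum_iF^{ii}$. Hence
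\begin{equation}\label{G}
\G:=-Lw\ge\delta\Big(1+\sum_iF^{ii}\Big).
\end{equation}
All error terms will be measured against $\G$. For instance, $|Lv|\le C\|v\|_{C^2}\G$.

For vectors $p,q$ and matrices $Z,Z'$, set
\[
\ip pq:=F^{ij}p_iq_j,\qquad\ip Z{Z'}:=F^{ij}(Z^TZ')_{ij},
\]
and denote the associated norms by $|\cdot|_F$. Writing $|Z|$ for the operator norm, we have
\[
|p|_F\le C|p|\sqrt\G,\quad|Z|_F\le C|Z|\sqrt\G,\quad|Z'Z|_F\le|Z'||Z|_F,\quad|Z^Tp|_F\le|p||Z|_F.
\]
We identify $\nabla v$ with the vector $(X_iv)$, and put
\[
\E:=\sum_{k\le n}|\nabla w_k|_F^2,\qquad\E':=\sum_{k<n}|\nabla w_k|_F^2.
\]
Differentiating \eqref{eqA} once gives $Lw_k=-2\ip{\partial_kX}{HX}+O(\sqrt K\G)$. Therefore
\begin{equation}\label{first}
|Lw_k|\le C\big(\sqrt{\G\E}+\sqrt K\G\big),\qquad1\le k\le n.
\end{equation}
By \eqref{row}, \emph{in an adapted chart \eqref{first} holds with $\E'$ in place of $\E$}.

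\subsection{An Operator on the Tangent Bundle}\label{secop}
Let $(x,\zeta)$ be the induced coordinates on $TM$. Fix a point $x_0$ with $X(x_0)=I$, a unit vector $\xi$ at $x_0$, a matrix $P\in\mathfrak u(m)$ and a number $r$. With all quantities evaluated at $x_0$, put
\[
S:=X_\xi+P+rI,\qquad\dot b^k:=F^{ij}\partial_\xi B^k_{ij},\qquad\theta^k:=\dot b^k+2rb^k,
\]
where $X_\xi=\partial_\xi X$. Define constant coefficient operators by
\[
Y_i:=\partial_{x_i}+S_{ki}\partial_{\zeta_k},\qquad\LL:=F^{ij}Y_iY_j+b^k\partial_{x_k}+\theta^k\partial_{\zeta_k}.
\]
They will be evaluated only at $(x_0,\xi)$. There, $\LL v=Lv$ for functions of $x$ alone, and $\LL\Psi\le0$ if $\Psi$ has a local maximum. If $E=E(x,\zeta,p)$ is smooth, then
\begin{equation}\label{chain}
\LL\big[E(x,\zeta,Dw)\big]=E_{p_kp_l}\ip{\nabla w_k}{\nabla w_l}+E_{p_k}Lw_k+2\ip{YE_{p_k}}{\nabla w_k}+\LL E,
\end{equation}
where $p$ is held fixed in the last two terms. We write $w_{\zeta\zeta}:=w_{ij}\zeta_i\zeta_j$.

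\begin{lem}\label{lemsecond}
If $r=0$, then
\begin{equation}\label{rot}
\begin{split}
\LL w_{\zeta\zeta}\ge&-C\sqrt\E\big(\sqrt\G+(1+|P|)|P|_F\big)-C\sqrt K\G\\
&-C\big(|H\xi|+\sqrt K(1+|P|)\big)\sqrt\G\,|P|_F.
\end{split}
\end{equation}
If $P=0$ and the chart is adapted, then
\begin{equation}\label{time}
\LL w_{\zeta\zeta}\ge-C(1+r^2)\big(\sqrt{\G\E'}+\sqrt K\G\big).
\end{equation}
\end{lem}
\begin{proof}
For any $P$ and $r$, the definition of $\LL$ gives
\begin{equation}\label{Lw}
\LL w_{\zeta\zeta}=Lw_{\xi\xi}+4\ip S{H_\xi}+2\ip S{HS}+2\theta^kw_{k\xi}.
\end{equation}
Suppose that $r=0$. Along the line $x_0+t\xi$, put $\tilde X(t)=Xe^{tP}$ and
\[
\tilde A(t)=e^{-tP}Ae^{tP}=\tilde X^TH\tilde X+e^{-tP}Re^{tP}.
\]
Then $\tilde X'(0)=S$ and $\tilde X''(0)=S_2:=X_{\xi\xi}+2X_\xi P+P^2$. By unitary invariance, $F(\tilde A(t))=h(x_0+t\xi)$. Concavity now yields
\begin{align*}
h_{\xi\xi}\le F^{ij}\tilde A_{ij}''(0)={}&F^{ij}w_{\xi\xi ij}+4\ip S{H_\xi}+2\ip S{HS}+2\ip{S_2}H\\
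&+F^{ij}(R_{\xi\xi})_{ij}+4\ip P{R_\xi}+2\ip P{RP}+2\ip{P^2}R.
\end{align*}
Since $F^{ij}(R_{\xi\xi})_{ij}=b^kw_{k\xi\xi}+2\dot b^kw_{k\xi}+O(\sqrt K\G)$, comparison with \eqref{Lw} shows that
\begin{equation}\label{Lw2}
\LL w_{\zeta\zeta}\ge-2\ip{S_2}H-4\ip P{R_\xi}-2\ip P{RP}-2\ip{P^2}R-C\sqrt K\G.
\end{equation}
We have $|H|_F=\sqrt\E$, $|R|\le C\sqrt K$, $|R_\xi|\le C(|H\xi|+\sqrt K)$ and $|S_2|_F\le C\big(\sqrt\G+(1+|P|)|P|_F\big)$. This proves \eqref{rot}.

Now let $P=0$, and let $\LL^0$ be the operator with $r=0$. By \eqref{Lw},
\[
\LL w_{\zeta\zeta}=\LL^0w_{\zeta\zeta}+4rLw_\xi+4r\ip{X_\xi}H-2r^2(\G+b^kw_k).
\]
By \eqref{Lw2}, $\LL^0w_{\zeta\zeta}\ge-2\ip{X_{\xi\xi}}H-C\sqrt K\G$. In an adapted chart, \eqref{row} bounds both $|\ip{X_\xi}H|$ and $|\ip{X_{\xi\xi}}H|$ by $C\sqrt{\G\E'}$. Together with \eqref{first}, this gives \eqref{time}.
\end{proof}

\section{A Preliminary Estimate}\label{seczero}
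\begin{thm}
On $M$ we have
\begin{equation}\label{C0}
c\,d\le w\le C\,d.
\end{equation}
In particular, $|\nabla w|\le C$ on $\partial M$. Moreover, at any point and for any $\Lambda\ge0$,
\begin{equation}\label{oneside}
\nabla^2w\le\Lambda g\quad\Longrightarrow\quad|\nabla^2w|\le C(\Lambda+\sqrt K).
\end{equation}
\end{thm}
\begin{proof}
Let $\rho$ be smooth, positive in the interior and equal to $d$ near $\partial M$. By \eqref{G}, $L(w-c\rho)<0$ for small $c$, so $w\ge c\rho$ by the minimum principle.

Define $\Delta_Wv:=\tr_\omega(\ddb v+W(\md v))$. Since $\Gamma\subset\Gamma_1$, we have $\Delta_Ww\ge-C$. Hence $w\le Cv$, where $v$ solves $\Delta_Wv=-1$ with $v|_{\partial M}=0$. This proves \eqref{C0}. The inequality $\Delta_Ww\ge-C$ also gives $\tr_g\nabla^2w\ge-C\sqrt K$, which implies \eqref{oneside}.
\end{proof}

\section{Second Order Estimate on the Boundary}\label{secbd}
For $0\le t\le d_0$, put $N_t:=\sup_{\{d=t\}}|\nabla^2w|$.

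\begin{thm}\label{thmbd}
There are uniform constants $d_1\in(0,d_0)$ and $C$ such that, for every $\beta\in(0,d_1]$,
\[
N_0\le CN_{d_1}+C_\beta K,\qquad N_\beta\le C\beta N_{d_1}+C_\beta K.
\]
\end{thm}

All charts in this section are adapted. We start with a form of the usual barrier argument (cf.\ \cite{CKNS,Guan98,CP,FGZ,Y3}). There is a uniform $r_0>0$ such that each boundary point is the centre $0$ of a half ball $\Omega=\{|x|<r_0,\ x_n>0\}$ in an adapted chart.

\begin{lem}\label{lembar}
Let $v$ be one of the functions $\pm w_k$, $1\le k\le n$. Suppose that $\Theta\ge\sqrt K$, $|\ell|\le\Theta$ and
\[
v(x',0)\le v(0)+\ell\cdot x'+\Theta|x'|^2\quad\text{for }|x'|\le r_0.
\]
Then $v_n(0)\le C\Theta$.
\end{lem}
\begin{proof}
Let $V=\sum_{k<n}w_k^2$. By \eqref{first}, $LV\ge\E'-CK\G$, and hence
\[
L(v+K^{-1/2}V)\ge K^{-1/2}\E'-C\sqrt{\G\E'}-C\sqrt K\G\ge-C\sqrt K\G.
\]
Consider
\[
Z=v-v(0)-\ell\cdot x'+K^{-1/2}V-C_1\Theta|x|^2-C_2\Theta w.
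\]
The functions $V$ and $w$ vanish on $\partial M$, and $w\ge0$. So $Z\le0$ on $\partial\Omega$ for a large uniform $C_1$. Then $LZ>0$ in $\Omega$ for a large uniform $C_2$, and thus $Z\le0$ in $\Omega$. Since $Z(0)=0$ and $V_n(0)=0$, we get $v_n(0)\le C_2\Theta w_n(0)\le C\Theta$.
\end{proof}

For $k<n$ the function $w_k$ vanishes on $\partial M$. So the lemma gives
\begin{equation}\label{mixed}
|w_{kn}|\le C\sqrt K\quad\text{on }\partial M,\qquad k<n.
\end{equation}
To apply the lemma to $v=w_n$, we need an upper bound for the Hessian of $w_n|_{\partial M}$. Take parameters $0<\kappa\le\ve\le\beta\le d_1\le1/4$. On $\{d\le d_1\}$, set
\[
s:=d+\ve,\qquad t:=w+\ve,\qquad\gamma:=(t/s^2)^\beta,\qquad\phi:=\kappa+w-Tw^2,
\]
and define
\begin{equation}\label{Phi}
\Phi(x,\zeta):=a\beta\gamma\,\zeta_n^2+\phi\,|\zeta|^2.
\end{equation}
Here $|\zeta|$ is the norm of $g$, and $\zeta_n=\zeta(d)$ does not depend on the adapted chart. The constants $T$, $a$ and $d_1$ will be chosen in this order.

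By \eqref{C0}, $cs\le t\le Cs$. We shall take $d_1$ so small that $s^2\le t$ and $Tw\le1/4$. Then, with $C$ independent of $T$ and $a$,
\begin{equation}\label{sizes}
1\le\gamma\le Cs^{-\beta},\qquad\kappa+\tfrac12w\le\phi\le\kappa+w\le Cs,\qquad\tfrac12\le\phi'\le1,
\end{equation}
where $\phi'=1-2Tw$.

\begin{lem}\label{lemPhi}
There are uniform constants $T,a,d_1$, independent of $\kappa,\ve,\beta$, with the following property. Let $d(x_0)\le d_1$, let $\xi$ be a unit vector at $x_0$, and let $\LL$ be the operator with
\begin{equation}\label{r}
P=0,\qquad r=\frac{\beta\xi_n}{2s(x_0)}.
\end{equation}
Then at $(x_0,\xi)$,
\[
\LL\Phi\le-\tfrac14\G+\ve^{-2}|D_\zeta\Phi|_F^2.
\]
\end{lem}
\begin{proof}
In this proof the constants $C,C_1,C_2,c_1$ do not depend on $T$ or $a$. By \eqref{row},
\[
Y_i\zeta_n=r\delta_{in},\qquad\LL\zeta_n=\dot b^n+2rb^n,\qquad Y_is=\delta_{in},\qquad\LL s=b^n.
\]
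Put $y=\zeta_ns^{-\beta}$, so that $\gamma\zeta_n^2=t^\beta y^2$. The choice \eqref{r} cancels the terms of $\LL y$ which contain $b^n$, and we find
\[
Y_iy=-\frac{\beta y}{2s}\delta_{in},\qquad\LL y=s^{-\beta}\dot b^n+\beta y\frac{F^{nn}}{s^2}.
\]
Let $e_n$ be the last coordinate vector. Using $\beta\le1/4$, we obtain
\begin{align*}
\LL(\gamma\zeta_n^2)
&=\beta\gamma\xi_n^2\Big[-\frac\G t-(1-\beta)\frac{|\nabla w|_F^2}{t^2}+\Big(2+\frac\beta2\Big)\frac{F^{nn}}{s^2}-2\beta\frac{\ip{\nabla w}{e_n}}{st}\Big]+2\gamma\xi_n\dot b^n\\
&\le\beta\gamma\xi_n^2\Big[-\frac\G t-\frac{|\nabla w|_F^2}{2t^2}+\frac{3F^{nn}}{s^2}\Big]+C\gamma|\xi_n|\G.
\end{align*}
Multiply by $a\beta$ and substitute $\beta\xi_n=2rs$. The last term becomes $Ca\gamma|r|s\G$, and Young's inequality gives
\begin{equation}\label{part1}
\LL(a\beta\gamma\zeta_n^2)\le-c_1a\gamma r^2\big(s\G+|\nabla w|_F^2\big)+12a\gamma r^2F^{nn}+Ca\gamma s\G.
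\end{equation}

Next, $Y_i|\zeta|^2=O(1+|r|)$ and $\LL|\zeta|^2=O((1+r^2)\G)$. By \eqref{sizes},
\begin{equation}\label{part2}
\begin{split}
\LL(\phi|\zeta|^2)&\le-\tfrac12\G-2T|\nabla w|_F^2+C(1+|r|)\sqrt\G\,|\nabla w|_F+Cs(1+r^2)\G\\
&\le-\tfrac38\G-2T|\nabla w|_F^2+C_1(1+r^2)\big(s\G+|\nabla w|_F^2\big).
\end{split}
\end{equation}

It remains to control the term of \eqref{part1} which contains $F^{nn}$. We have $D_\zeta\Phi=4a\gamma rs\,e_n+2\phi\xi$, so
\[
16a^2\gamma^2r^2s^2F^{nn}\le2|D_\zeta\Phi|_F^2+Cs^2\G.
\]
Since $\gamma\ge1$ and $s\ge\ve$, it follows for $a\ge2$ that
\begin{equation}\label{part3}
12a\gamma r^2F^{nn}\le\ve^{-2}|D_\zeta\Phi|_F^2+C_2a^{-1}\G.
\end{equation}
Take $T=C_1$ and $a=\max\{2,C_1/c_1,16C_2\}$. Then \eqref{part1}, \eqref{part2} and \eqref{part3} give
\[
\LL\Phi\le\big(-\tfrac5{16}+C_1s+Ca\gamma s\big)\G+\ve^{-2}|D_\zeta\Phi|_F^2.
\]
Finally, $\gamma s\le Cs^{3/4}$ and $s\le2d_1$. So the lemma holds once $d_1$ is small.
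\end{proof}

\begin{proof}[Proof of Theorem \ref{thmbd}]
Let $\nabla^0$ be the Levi-Civita connection of the product metric on $\partial M\times[0,d_0]$. In an adapted chart,
\[
\nabla^0\md w(\zeta,\zeta)=w_{\zeta\zeta}-\sum_{i,j,k<n}\Upsilon^k_{ij}(x')\zeta_i\zeta_jw_k,
\]
where $\Upsilon^k_{ij}$ are the Christoffel symbols of $\partial M$. Write $|\nabla'w|^2=|\nabla w|^2-w_n^2$, which involves only the $w_k$ with $k<n$. Define
\[
U_0:=\nabla^0\md w(\zeta,\zeta)+|\zeta|^2|\nabla'w|^2+\zeta_n^2w_n^2,\qquad U:=U_0-\mu|\zeta_n||\zeta|.
\]
By \eqref{mixed}, we can fix $\mu=C\sqrt K$ so that
\begin{equation}\label{Ubd}
U\le(N_0+K)\zeta_n^2\quad\text{on }\partial M.
\end{equation}
Throughout the collar we have
\begin{equation}\label{UH}
|U-\nabla^2w(\zeta,\zeta)|\le CK|\zeta|^2.
\end{equation}
Let $\Theta$ be the maximum of $U/\Phi$ over the unit vectors based in $\{d\le d_1\}$, attained at $(x_0,\xi)$. We claim that
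\begin{equation}\label{Theta}
\Theta\le\Theta_*:=C\big(N_{d_1}+\beta^{-1}\ve^\beta N_0\big)+C_{\beta,\ve}K,
\end{equation}
with constants independent of $\kappa$. We may assume that $\Theta>0$.

\textbf{Case 1:} $d(x_0)=0$ or $d(x_0)=d_1$. On $\partial M$ we have $\Phi\ge a\beta\ve^{-\beta}\zeta_n^2$, and \eqref{Ubd} gives the claim. On $\{d=d_1\}$ we have $\Phi\ge c|\zeta|^2$, and \eqref{UH} gives the claim.

\textbf{Case 2:} $0<d(x_0)<d_1$. Let $\LL$ be given by \eqref{r}, so that $|r|\le\ve^{-1}$. By homogeneity in $\zeta$, we have $U-\Theta\Phi\le0$ near $(x_0,\xi)$, with equality at that point. We first show that there is $\nu\in[-\mu,\mu]$ such that $\tilde U:=U_0-\nu\zeta_n|\zeta|$ satisfies
\begin{equation}\label{crit}
D_\zeta\tilde U=\Theta D_\zeta\Phi,\qquad\LL\tilde U\le\Theta\LL\Phi\qquad\text{at }(x_0,\xi).
\end{equation}
If $\xi_n\ne0$, take $\nu=\mu\,\mathrm{sgn}\,\xi_n$. If $\xi_n=0$, take $\nu=\partial_{\zeta_n}(U_0-\Theta\Phi)(x_0,\xi)$. The inequality $U_0-\Theta\Phi\le\mu|\zeta_n||\zeta|$ shows that $|\nu|\le\mu$. The function $\tilde U-\Theta\Phi$ then has a critical point at $(x_0,\xi)$, and its restriction to $\{\zeta_n=0\}$ has a maximum there. In this case $r=0$, so the constant vector fields $Y_i$ are tangent to $\{\zeta_n=0\}$. Hence \eqref{crit} holds.

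Write $\tilde U=w_{\zeta\zeta}+E(x,\zeta,Dw)$, and set $\tilde\E:=\E'+\xi_n^2|\nabla w_n|_F^2$. The first term on the right of \eqref{chain} equals $2\tilde\E$. For the other terms, we have
\begin{gather*}
|E_{p_k}|\le C\sqrt K,\qquad|\LL E|\le C_\ve K\G,\\
|Y_iE_{p_k}|\le C_\ve\sqrt K\ \ (k<n),\qquad|Y_iE_{p_n}|\le C_\ve\sqrt K|\xi_n|.
\end{gather*}
Thus \eqref{first}, \eqref{chain} and \eqref{time} yield
\[
\LL\tilde U\ge2\tilde\E-C_\ve\big(K\G\tilde\E\big)^{1/2}-C_\ve K\G\ge\tilde\E-C_\ve K\G.
\]
Also $D_\zeta\tilde U=2\xi_k\nabla w_k+O(K)$, and so $|D_\zeta\tilde U|_F^2\le C(\tilde\E+K^2\G)$. Combining these bounds with \eqref{crit} and Lemma \ref{lemPhi}, we obtain
\begin{align*}
0&\ge\tilde\E-C_\ve K\G+\frac\Theta4\G-\frac{|D_\zeta\tilde U|_F^2}{\ve^2\Theta}\\
&\ge\Big(1-\frac{C_\ve}\Theta\Big)\tilde\E+\Big(\frac\Theta4-C_\ve K-\frac{C_\ve K^2}\Theta\Big)\G.
\end{align*}
Since $\G>0$, it follows that $\Theta\le C_\ve K$. This proves \eqref{Theta}.

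We may assume that $\Theta_*\ge K$. Let $\kappa\to0$ in the inequality $U\le\Theta_*\Phi$. For vectors with $\zeta_n=0$, we get
\[
\nabla^0\md w(\zeta,\zeta)\le\Theta_*w|\zeta|^2.
\]
The left side is the Hessian of $w(\cdot,d)$ on $\partial M$. As $d\to0$, the function $w(\cdot,d)/d$ tends to $q:=w_n|_{\partial M}$ in $C^2(\partial M)$. Therefore the Hessian of $q$ on $\partial M$ is at most $C\Theta_*g$. Also $|\nabla q|\le C\sqrt K$ by \eqref{mixed}. Lemma \ref{lembar}, applied to $v=w_n$, now gives $w_{nn}\le C\Theta_*$ on $\partial M$. By \eqref{mixed} and \eqref{oneside},
\[
N_0\le C\Theta_*\le C\big(N_{d_1}+\beta^{-1}\ve^\beta N_0\big)+C_{\beta,\ve}K.
\]
Choose $\ve=\ve(\beta)$ so small that $C\beta^{-1}\ve^\beta\le1/2$. Then both $N_0$ and $\Theta_*$ are at most $CN_{d_1}+C_\beta K$. This is the first assertion.

On $\{d=\beta\}$, \eqref{sizes} gives $\gamma\le C\beta^{-\beta}\le Ce^{1/e}$ and $\phi\le C\beta$. So $\Phi\le C\beta|\zeta|^2$ there. By \eqref{UH} and \eqref{oneside}, $N_\beta\le C\beta\Theta_*+CK$, which is the second assertion.
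\end{proof}

\section{Second Order Interior Estimate}\label{secint}
\begin{thm}\label{thmint}
There is a uniform constant $C$ such that, for every $t\in[0,d_0]$,
\[
\sup_{\{d\ge t\}}|\nabla^2w|\le C(K+N_t).
\]
\end{thm}
On closed manifolds, an estimate of this form was proved in \cite{CHZ,HZ} under \eqref{A2} and a further condition on $f$. We give a different proof, in which a rotation $P$ replaces the analysis of the second derivatives of $F$.

\begin{proof}
For a constant $a\ge1$ to be chosen, put
\[
U:=\nabla^2w(\zeta,\zeta)+|\zeta|^2|\nabla w|^2,\qquad\psi:=e^{a(\sup_Mw-w)},\qquad\Phi:=e^{-\psi}|\zeta|^2.
\]
By \eqref{C0}, $1\le\psi\le C_a$. Let $U/\Phi$ attain its maximum over the unit vectors based in $\{d\ge t\}$ at $(x_0,\xi)$, and set $\Lambda=U(x_0,\xi)$. In view of \eqref{oneside}, it is enough to prove that $\Lambda\le C(K+N_t)$ for some uniform $a$. This is clear if $d(x_0)=t$. So we assume that $d(x_0)>t$ and $\Lambda\ge2K$.

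Use normal coordinates at $x_0$ with $X(x_0)=I$. Then $H\xi=(\Lambda-|\nabla w|^2)\xi$ at $x_0$. Since $|H\xi|_F\le|H|_F$, this gives
\begin{equation}\label{xi}
|H\xi|\le\Lambda,\qquad\Lambda^2|\xi|_F^2\le4\E.
\end{equation}
Let $z=\nabla\psi(x_0)$, so that $|z|^2\le C_aK$. Define
\[
Q:=\tfrac12\big(\xi z^T+(J_0\xi)(J_0z)^T\big),\qquad P:=Q-Q^T.
\]
The matrix $Q$ commutes with $J_0$, so $P\in\mathfrak u(m)$. Since $(F^{ij})$ commutes with $J_0$, we have
\[
Q^T\xi=\tfrac12z,\qquad|Q|_F^2=\tfrac12|z|_F^2,\qquad\tau^2:=|Q^T|_F^2=\tfrac12|z|^2|\xi|_F^2,\qquad|Q\xi|_F\le\tau.
\]
Together with \eqref{xi}, these imply
\begin{equation}\label{Pbd}
|P|^2\le C_aK,\qquad|P|_F\le|z|_F+\tau,\qquad\tau^2\le C_aK\E/\Lambda^2,
\end{equation}
and also
\begin{equation}\label{cancel}
\begin{split}
|z|_F^2-4\ip z{P^T\xi}+2|P|_F^2&\le-|z|_F^2+4|z|_F\tau+2\big(|z|_F/\sqrt2+\tau\big)^2\\
&\le7|z|_F\tau+2\tau^2.
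\end{split}
\end{equation}

Let $\LL$ be the operator with this $P$ and with $r=0$. Write $U=w_{\zeta\zeta}+E(x,\zeta,Dw)$. The first term on the right of \eqref{chain} equals $2\E$, and
\[
|E_{p_k}|\le C\sqrt K,\qquad|YE_{p_k}|_F\le C\sqrt K\big(\sqrt\G+|P|_F\big),\qquad|\LL E|\le CK\big(\G+|P|_F^2\big).
\]
From \eqref{first}, \eqref{chain}, \eqref{rot}, \eqref{xi} and Young's inequality, we deduce that
\begin{equation}\label{LU}
\LL U\ge\E-C\big(K+|P|^2\big)|P|_F^2-C\Lambda\big(\G+\sqrt\G\,|P|_F\big).
\end{equation}
On the other hand, $Y|\zeta|^2=2S^T\xi$, $\LL|\zeta|^2=2|S|_F^2+O(\G)$ and $L\psi=a\psi\G+|z|_F^2/\psi$. Recall that $S=X_\xi+P$. By \eqref{Pbd} and \eqref{cancel},
\begin{equation}\label{LPhi}
\begin{split}
e^\psi\LL\Phi&=-L\psi+|z|_F^2-4\ip z{S^T\xi}+2|S|_F^2+O(\G)\\
&\le-a\psi\G-\frac{|z|_F^2}\psi+7|z|_F\tau+2\tau^2+C\G+C\sqrt\G\,(|z|_F+\tau).
\end{split}
\end{equation}
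At the maximum point, $0\ge\Lambda^{-1}\LL U-e^\psi\LL\Phi$. Insert \eqref{LU} and \eqref{LPhi}, and use
\[
C\sqrt\G\,|z|_F+7|z|_F\tau\le\frac{|z|_F^2}{2\psi}+C^2\psi\G+49\psi\tau^2.
\]
With \eqref{Pbd}, we arrive at
\[
0\ge(a-C)\psi\G+\Big(1-\frac{C_aK}\Lambda\Big)\Big(\frac\E\Lambda+\frac{|z|_F^2}{2\psi}\Big),
\]
where $C$ does not depend on $a$. Taking $a=C+1$ gives $\Lambda\le C_aK$.
\end{proof}

\begin{cor}\label{corquad}
We have $\sup_M|\nabla^2w|\le CK$. The constant is uniform, and in particular it does not depend on $f$.
\end{cor}
\begin{proof}
Theorem \ref{thmint} with $t=\beta$, followed by Theorem \ref{thmbd}, gives
\[
N_{d_1}\le C(K+N_\beta)\le C\beta N_{d_1}+C_\beta K.
\]
Fix $\beta$ with $C\beta\le1/2$. Then $N_{d_1}\le CK$, and so $N_0\le CK$ by Theorem \ref{thmbd}. Now apply Theorem \ref{thmint} with $t=0$.
\end{proof}

\section{First Order Estimate}\label{secgrad}
We use the following Liouville theorem, which extends that of \cite{DK}.

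\begin{thm}[{Sz\'ekelyhidi \cite[Definition 15 and Theorem 20]{Sz}}]\label{liouville}
Let $\Gamma'\subsetneq\R^m$ be an open symmetric convex cone containing $\Gamma_m$, and let $v$ be a bounded Lipschitz function on $\C^m$. Suppose that for every $C^2$ function $\eta$, the eigenvalues of the complex Hessian of $\eta$ lie in $\overline{\Gamma'}$ at each local maximum of $v-\eta$, and lie outside $\Gamma'$ at each local minimum of $v-\eta$. Then $v$ is constant.
\end{thm}

As \eqref{A3} is not assumed, we apply this theorem to the asymptotic cone of $f$ (compare \cite{Y4}). Put
\[
\mathcal R:=\Big\{\mu\in\overline\Gamma:\ \sum_{i=1}^mf_i(\lambda)\mu_i\ge0\ \text{ for all }\lambda\in\Gamma\Big\}.
\]
This is a closed symmetric convex cone with $\overline{\Gamma_m}\subset\mathcal R\subset\overline{\Gamma_1}$. Its interior $\Gamma'$ therefore satisfies the hypotheses of Theorem \ref{liouville}, and $\overline{\Gamma'}=\mathcal R$. For $\lambda\in\Gamma$ and $\mu\in\mathcal R$, we have $\lambda+\mu\in\Gamma$ and $f(\lambda+\mu)\ge f(\lambda)$.

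\begin{lem}\label{lemcone}
Let $\lambda^{(j)},\underline\lambda^{(j)}\in\Gamma$ be sequences such that $\underline\lambda^{(j)}$ and $f(\lambda^{(j)})$ are bounded and $f(\lambda^{(j)})<f(\underline\lambda^{(j)})$. If $K_j\to\infty$ and $\lambda^{(j)}/K_j\to\mu$, then $\mu\in\partial\Gamma'$.
\end{lem}
\begin{proof}
Clearly $\mu\in\overline\Gamma$. For $\lambda\in\Gamma$, concavity gives $f(\lambda^{(j)})\le f(\lambda)+Df(\lambda)\cdot(\lambda^{(j)}-\lambda)$. Dividing by $K_j$ and letting $j\to\infty$ shows that $\mu\in\mathcal R$. If $\mu\in\Gamma'$, then $\lambda^{(j)}-\underline\lambda^{(j)}\in\mathcal R$ for large $j$. This would give $f(\lambda^{(j)})\ge f(\underline\lambda^{(j)})$, which is false.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{lemstrict}, we may assume that $\ub\in C^4(M)$ is $\delta$-strict. By \eqref{C0} and Corollary \ref{corquad}, it remains to bound $K$. We first show that
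\begin{equation}\label{near}
|\nabla w|^2\le C(1+Kd)\quad\text{on }M.
\end{equation}
If $d(x)\le1/K$, integrate $\nabla^2w$ along a shortest geodesic from $x$ to $\partial M$. Otherwise, let $l=\frac12\sqrt{d(x)/K}\le\frac12d(x)$. Taylor's formula along the geodesic of length $l$ in the direction $-\nabla w(x)$ gives
\[
0\le w(x)-l|\nabla w(x)|+CKl^2.
\]
Since $w\le Cd$, we obtain \eqref{near}.

Suppose that there are triples $(u_j,\ub_j,h_j)$, with the same $\delta$ and with $\|\ub_j\|_{C^4}$ and $\|h_j\|_{C^2}$ bounded, such that $K_j\to\infty$. From here on the subscript $j$ labels the sequence. Let $|\nabla w_j|$ attain its maximum at $x_j$. By \eqref{near}, $d(x_j)\ge c$ for large $j$. So we may assume that $x_j$ tends to an interior point $x_\infty$. In coordinates with $X(x_\infty)=I$, put
\[
v_j(y):=w_j\big(x_j+K_j^{-1/2}y\big).
\]
These functions are defined on balls which exhaust $\R^n$. They are uniformly bounded in $C^2$ by \eqref{C0} and Corollary \ref{corquad}, and $|Dv_j(0)|\to1$. A subsequence converges in $C^1_{\mathrm{loc}}$ to a bounded, Lipschitz, nonconstant function $v$ on $\C^m$.

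Let $v-\eta$ have a local maximum at $y_0$. After adding $|y-y_0|^4$ to $\eta$, we may assume that the maximum is strict. Then $v_j-\eta$ has local maxima at points $y_j\to y_0$. Along a subsequence, $D^2v_j(y_j)\to H_0\le D^2\eta(y_0)$. By \eqref{eqA},
\[
K_j^{-1}A_j\big(x_j+K_j^{-1/2}y_j\big)\to H_0.
\]
Lemma \ref{lemcone}, applied to the eigenvalues of $\vartheta_{u_j}$ and $\vartheta_{\ub_j}$ at these points, gives $\lambda(H_0)\in\partial\Gamma'$. Hence $\lambda(D^2\eta(y_0))\in\overline{\Gamma'}$.

At a local minimum, the same argument gives $H_0\ge D^2\eta(y_0)$ with $\lambda(H_0)\in\partial\Gamma'$. Hence $\lambda(D^2\eta(y_0))\notin\Gamma'$. The entries of $\lambda(D^2\eta)$ are twice the eigenvalues of the complex Hessian of $\eta$. So $v$ is constant by Theorem \ref{liouville}, a contradiction.
\end{proof}

\section{Existence of Solutions and Examples}\label{secexist}
\begin{proof}[Proof of Theorem \ref{smooth}]
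A solution is a subsolution, so the condition is necessary. The difference of two admissible solutions satisfies a linear elliptic equation without zero order term, which gives uniqueness.

Suppose that there is an admissible subsolution. By Lemma \ref{lemstrict}, there is a smooth one $u_0$. Put
\[
h_t=(1-t)f(\lambda(\vartheta_{u_0}))+th,\qquad0\le t\le1,
\]
so that $h\le h_t\le h_0$. Applying Lemma \ref{lemstrict} to $u_0$ gives a smooth $\ub$ which is a $\delta$-strict subsolution for every $h_t$. The set of $t$ for which the problem with right-hand side $h_t$ has a smooth admissible solution contains $0$. It is open by the implicit function theorem.

Theorem \ref{main} bounds these solutions in $C^2(M)$, independently of $t$. By \eqref{A2}, their eigenvalues stay in a compact subset of $\Gamma$. So \eqref{eqA} is uniformly elliptic and concave in the real Hessian. The Evans--Krylov theorem and its boundary version (see \cite[Sections 17.4 and 17.8]{GT} and \cite{CKNS}) give a $C^{2,\alpha}(M)$ bound, and Schauder theory bounds all higher derivatives. Hence the set is closed, and it contains $t=1$.
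\end{proof}

\begin{proof}[Proof of Theorem \ref{degen}]
By Lemma \ref{lemstrict}, there is a $\delta$-strict subsolution $\ub\in C^{3,1}(M)$. Choose smooth $\ub_j$, bounded in $C^4$, with $\ub_j\to\ub$ in $C^2$. Choose smooth $h_j>h$, bounded in $C^2$, with $h_j\to h$ uniformly. For large $j$, the function $\ub_j$ is a $\delta/2$-strict subsolution for the data $h_j$ and $\ub_j|_{\partial M}$. Theorem \ref{smooth} provides solutions $u_j$, and Theorem \ref{main} bounds them in $C^2(M)$. A subsequence converges in $C^1(M)$ to some $u\in C^{1,1}(M)$ with $u=\varphi$ on $\partial M$.

At almost every interior point $x$, the function $u$ has a second order Taylor polynomial $\mathcal P$. For $\epsilon>0$, the function $u_j-\mathcal P-\epsilon|\cdot-x|^2$ has local maxima, and $u_j-\mathcal P+\epsilon|\cdot-x|^2$ has local minima, at points tending to $x$. Let $j\to\infty$ and then $\epsilon\to0$ along subsequences. We obtain forms $\vartheta^-\le\vartheta_u(x)\le\vartheta^+$ with $\lambda(\vartheta^\pm)\in\overline\Gamma$ and $f(\lambda(\vartheta^\pm))=h(x)$. By monotonicity, $\lambda(\vartheta_u(x))\in\overline\Gamma$ and $f(\lambda(\vartheta_u(x)))=h(x)$.

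We prove uniqueness among solutions which are continuous on $M$ and locally $C^{1,1}$ in the interior. Let $u_1,u_2$ be two of them, let $0<t<1$, and put $v=(1-t)u_1+t\ub-u_2$. Suppose that $v$ has a positive maximum, which must be interior. By Jensen's lemma \cite[Lemma A.3]{CIL}, there is a set of positive measure near the maximum point on which $\ddb v+W(\md v)\le t\delta\omega$. On this set,
\[
\vartheta_{u_2}\ge(1-t)\vartheta_{u_1}+t(\vartheta_{\ub}-\delta\omega).
\]
Concavity and \eqref{strict} give $h\ge h+t\delta$ there, which is impossible. Hence $v\le0$. Letting $t\to0$ gives $u_1\le u_2$, and the reverse inequality follows by symmetry.
\end{proof}

We end with two classical examples. In both, $M$ is the closed unit ball in $\C^2$, $\chi=0$, $W=0$, $f=\sigma_2^{1/2}$ and $h=0$. The uniqueness argument above applies to them, since it needs only a $\delta$-strict subsolution of class $C^2$.

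\begin{exa}[Gamelin \& Sibony \cite{GaS}]
The data $\varphi=(|z_1|^2-\frac12)^2$ are smooth, and $\varphi+2(|z|^2-1)$ is an admissible subsolution. The solution is
\[
u=\big(\max\{|z_1|^2-\tfrac12,\ |z_2|^2-\tfrac12,\ 0\}\big)^2,
\]
which is not $C^2$.
\end{exa}

\begin{exa}
For $3/2<p<2$, the data $\varphi=|z_2|^{2p}+2|z_1|^2$ are of class $C^{3,2p-3}$, and $\varphi+|z|^2-1$ is an admissible subsolution. The function $u=(1-|z_1|^2)^p+2|z_1|^2$ equals $\varphi$ on $\partial M$ and depends only on $z_1$. It satisfies
\[
\frac{\partial^2u}{\partial z_1\partial\bar z_1}=2-p(1-|z_1|^2)^{p-1}+p(p-1)|z_1|^2(1-|z_1|^2)^{p-2}>0.
\]
So $u$ is the solution, and it does not belong to $C^{1,1}(M)$.
\end{exa}

\begin{thebibliography}{99}
\bibitem{Bou} S. Boucksom, \emph{Monge--Amp\`ere equations on complex manifolds with boundary}, Lecture Notes in Math. 2038, Springer, 2012, 257--282.
\bibitem{CKNS} L. Caffarelli, J. J. Kohn, L. Nirenberg and J. Spruck, \emph{The Dirichlet problem for nonlinear second-order elliptic equations II}, Comm. Pure Appl. Math. 38 (1985), 209--252.
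\bibitem{CNS} L. Caffarelli, L. Nirenberg and J. Spruck, \emph{The Dirichlet problem for nonlinear second order elliptic equations III}, Acta Math. 155 (1985), 261--301.
\bibitem{Chen} X. X. Chen, \emph{The space of K\"ahler metrics}, J. Differential Geom. 56 (2000), 189--234.
\bibitem{Chu} J. Chu, \emph{$C^{1,1}$ regularity of degenerate complex Monge--Amp\`ere equations and some applications}, arXiv:1807.06201.
\bibitem{CHZ} J. Chu, L. Huang and J. Zhang, \emph{Fully non-linear elliptic equations on compact almost Hermitian manifolds}, Calc. Var. Partial Differential Equations 62 (2023).
\bibitem{CL} J. Chu and Y. Liu, \emph{Alternative proof of the gradient estimate for complex Hessian equations}, arXiv:2609.33091.
\bibitem{CTW} J. Chu, V. Tosatti and B. Weinkove, \emph{On the $C^{1,1}$ regularity of geodesics in the space of K\"ahler metrics}, Ann. PDE 3 (2017), Paper No. 15.
\bibitem{CP} T. C. Collins and S. Picard, \emph{The Dirichlet problem for the $k$-Hessian equation on a complex manifold}, Amer. J. Math. 144 (2022), 1641--1680.
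\bibitem{CIL} M. G. Crandall, H. Ishii and P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. 27 (1992), 1--67.
\bibitem{DK} S. Dinew and S. Ko{\l}odziej, \emph{Liouville and Calabi--Yau type theorems for complex Hessian equations}, Amer. J. Math. 139 (2017), 403--415.
\bibitem{FGZ} K. Feng, H. Ge and T. Zheng, \emph{The Dirichlet problem of fully nonlinear equations on Hermitian manifolds}, arXiv:1905.02412.
\bibitem{GaS} T. W. Gamelin and N. Sibony, \emph{Subharmonicity for uniform algebras}, J. Funct. Anal. 35 (1980), 64--108.
\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.
\bibitem{Guan98} B. Guan, \emph{The Dirichlet problem for complex Monge--Amp\`ere equations and regularity of the pluri-complex Green function}, Comm. Anal. Geom. 6 (1998), 687--703.
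\bibitem{GS} B. Guan and W. Sun, \emph{On a class of fully nonlinear elliptic equations on Hermitian manifolds}, Calc. Var. Partial Differential Equations 54 (2015), 901--916.
\bibitem{GuoSong} B. Guo and J. Song, \emph{Stability and gradient estimates for fully nonlinear elliptic equations on Hermitian manifolds}, arXiv:2609.39726.
\bibitem{HMW} Z. Hou, X.-N. Ma and D. Wu, \emph{A second order estimate for complex Hessian equations on a compact K\"ahler manifold}, Math. Res. Lett. 17 (2010), 547--561.
\bibitem{HZ} L. Huang and J. Zhang, \emph{Fully nonlinear elliptic equations with gradient terms on compact almost Hermitian manifolds}, arXiv:2112.02919.
\bibitem{ITW} N. Ivochkina, N. S. Trudinger and X.-J. Wang, \emph{The Dirichlet problem for degenerate Hessian equations}, Comm. Partial Differential Equations 29 (2004), 219--235.
\bibitem{Kr1} N. V. Krylov, \emph{Smoothness of the payoff function for a controllable diffusion process in a domain}, Math. USSR-Izv. 34 (1990), 65--95.
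\bibitem{Kr2} N. V. Krylov, \emph{Weak interior second order derivative estimates for degenerate nonlinear elliptic equations}, Differential Integral Equations 7 (1994), 133--156.
\bibitem{Sz} G. Sz\'ekelyhidi, \emph{Fully non-linear elliptic equations on compact Hermitian manifolds}, J. Differential Geom. 109 (2018), 337--378.
\bibitem{STW} G. Sz\'ekelyhidi, V. Tosatti and B. Weinkove, \emph{Gauduchon metrics with prescribed volume form}, Acta Math. 219 (2017), 181--211.
\bibitem{Y1} R. Yuan, \emph{Regularity of fully non-linear elliptic equations on Hermitian manifolds. II}, arXiv:2001.09238.
\bibitem{Y2} R. Yuan, \emph{Regularity of fully non-linear elliptic equations on Hermitian manifolds. III}, arXiv:2106.14837.
\bibitem{Y3} R. Yuan, \emph{On the regularity of Dirichlet problem for fully non-linear elliptic equations on Hermitian manifolds}, arXiv:2203.04898.
\bibitem{Y4} R. Yuan, \emph{Fully non-linear elliptic equations on complex manifolds}, arXiv:2404.12350.
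\bibitem{Zhang} J. Zhang, \emph{A subsolution theorem for the Monge--Amp\`ere equation over an almost Hermitian manifold}, arXiv:2107.00167.
\bibitem{Zhou} W. Zhou, \emph{Interior regularity of fully nonlinear degenerate elliptic equations, I: Bellman equations with constant coefficients}, arXiv:1302.7062.
\end{thebibliography}

\end{document}
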